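# Approximate Nash equilibria of many-player games: a polynomial-time scheme and the optimal grid size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arieli and Babichenko proved that every $n$-player game has a profile, on a grid independent of $n$, in which most players approximately best respond. We prove that there is a profile in which *all* players approximately best respond and most lie on such a grid, at all scales simultaneously. This gives a deterministic polynomial-time approximation scheme for well-supported Nash equilibria of normal-form games with a bounded number of actions and any number of players. We also determine the grid size needed when every player must lie on the grid. It is $\Theta(\sqrt{\log n})$ for approximate equilibria and $\Theta(\log n)$ for well-supported ones.

## 1. Introduction

A game has $n\ge2$ players, $m\ge2$ actions per player, and payoffs $u_i:[m]^n\to[0,1]$. Its payoff table has $N=nm^n$ entries. Let $X$ be the polytope of mixed profiles $x=(x_{ia})$, and let $0<\epsilon\le1$. A profile is

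- an *$\epsilon$-Nash equilibrium* ($\epsilon$-NE) if no player can gain more than $\epsilon$ by deviating;
- an *$(\epsilon,\delta)$-weak equilibrium* if at most $\delta n$ players can gain more than $\epsilon$;
- an *$\epsilon$-well-supported equilibrium* ($\epsilon$-WSNE) if $u_i(b,x_{-i})\le u_i(a,x_{-i})+\epsilon$ for all $i,a,b$ with $x_{ia}>0$.

Every $\epsilon$-WSNE is an $\epsilon$-NE. A strategy or profile is *$k$-uniform* if all its probabilities are multiples of $1/k$. Logarithms are natural unless marked.

### Previous results

Lipton, Markakis and Mehta [LMM] proved that two-player games have $k$-uniform $\epsilon$-NE with $k=O(\epsilon^{-2}\log m)$. For $n$ players, the best bound I know is $k=O(\epsilon^{-2}\log(mn/\epsilon))$, due to Babichenko, Barman and Peretz [BBP, BP]. Exhaustive search then examines
$$\min\left\{N^{O(\epsilon^{-2}\log(mn/\epsilon))},\ (\log(mn)/\epsilon)^{O(nm)}\right\}\tag{1}$$
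profiles. For fixed $m$ and $\epsilon$, this is $N^{O(\log\log\log N)}$.

Arieli and Babichenko [AB, Theorem 1] removed the dependence on $n$ by weakening the solution concept. They showed that $k=O(\epsilon^{-2}\log(m/(\epsilon\delta)))$ suffices for an $(\epsilon,\delta)$-weak equilibrium. For fixed $m,\epsilon,\delta$, such an equilibrium can therefore be found in time $\mathrm{poly}(N)$.

These papers leave two questions open, even for $m=2$.

1. Can an $\epsilon$-NE be found in time $\mathrm{poly}(N)$?
2. Does a grid size independent of $n$ suffice for $\epsilon$-NE?

The later work I know of does not settle them. The conditional hardness results [R, DLWZ] concern growing $m$. The polynomial-time algorithm of [TDF] allows any $m$, but has error $1-\Theta(1/n)$. The smoothed bound of [ADDYZ] is $n^{O(n)}$ for fixed $m$. The Beck–Fiala conjecture, which [AB] related to a special class of games, was proved in 2026 by Guo, Fang and Lu (see [KL]), but that connection does not cover general games.

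### New results

The answer to the first question is yes, and the answer to the second is no. Put
$$\ell=\lceil\log_2(4m^2)\rceil,\qquad \kappa=\ell/\epsilon^2=\Theta(\epsilon^{-2}\log m).$$

**Theorem 1.** There is an absolute constant $C$ such that every game has an $\epsilon$-WSNE $x$ with the following property. For every $\delta\in(0,1)$ and every power of two $k\ge C\kappa\log^4(\kappa/\delta)$, all but at most $\delta n$ of the strategies $x_i$ are $k$-uniform.

The exceptional players in [AB] may have arbitrary regret. Here they are $\epsilon$-best responding and merely use a finer grid. Because one equilibrium works for all $\delta$, we obtain a short list of candidates.

**Theorem 2.** There is an explicit list of at most
$$\min\left\{N^{O(\epsilon^{-2}\log m)},\ (2/\epsilon)^{O(nm)}\right\}\tag{2}$$
profiles, depending only on $n,m,\epsilon$, that contains an $\epsilon$-WSNE of every game. The implied constants are absolute. For rational input, an $\epsilon$-WSNE can be found deterministically in time polynomial in (2) and the input length. In particular, the time is polynomial for fixed $m$ and $\epsilon$.

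The first bound in (2) has the two-player exponent of [LMM], for any number of players. For binary actions and small constant $\epsilon$, the bound $2^{O(n)}$ is optimal up to the constant in the exponent, since $2^{\Omega(n)}$ payoff queries are necessary [R].

The last theorem gives the optimal form of the theorem of [AB] for fixed $m$ and $\epsilon$.

**Theorem 3.**

(a) For $0<\delta<1$, every game has a $k$-uniform $(\epsilon,\delta)$-weak equilibrium for every integer $k\ge17m^2\epsilon^{-3/2}\sqrt{\log(2/\delta)}$.

(b) Fix $m\ge2$ and $0<\epsilon<1/2$. For $0<\delta\le1/2$, the least $k$ such that every $n$-player game has a $k$-uniform $(\epsilon,\delta)$-weak equilibrium is
$$\Theta\left(\sqrt{\log\min\{n,1/\delta\}}\right).$$
In particular, the least $k$ for $\epsilon$-NE is $\Theta(\sqrt{\log n})$.

(c) Fix $m\ge2$ and $0<\epsilon<1$. The least $k$ such that every $n$-player game has a $k$-uniform $\epsilon$-WSNE is $\Theta(\log n)$.

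The upper bound in (c) is the sampling bound of [BBP]. The other bounds in Theorem 3 are new.

### Method

The proof of Theorem 1 does not round a given equilibrium. We divide $X$ into cells, using finer grids for cells of lower dimension, in the spirit of Spencer's partial colouring [S]. To each cell we attach a set of profitable deviations, defined by a smooth potential. A bound on the Hessian of this potential shows that the set has no homology in the relevant degree. A homological Sperner argument then forces some vertex to be an equilibrium.

Homological Sperner arguments appear in Meshulam [Me]. The use of Morse indices follows the Andreotti–Frankel argument [Mi, §7]. The potential combines Shtarkov's maximum-likelihood envelope from universal coding with a regularized maximum, as used in discrepancy theory by Pesenti and Vladu [PV]. Constants are not optimized.

## 2. A multiscale cell decomposition

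### Parameters

Let $B=2^{22}$ and $J=\lceil\log_2(n\kappa)\rceil$. For integers $j\ge0$ define
$$g_j=1+\max\{J-j,0\},\qquad k_j=\text{the least power of two that is at least }B\kappa g_j^4,$$
$$\alpha_j=144\,\epsilon\kappa g_j^2\,2^{-j},\qquad K_j=n\log\left(1+\frac{2^{j+2}}{nk_j}\right).$$
The sequence $\alpha_j$ is decreasing, $k_{j+1}$ divides $k_j$, and $k_j/k_{j+1}\le16$. We claim that
$$\sum_{j\ge0}\alpha_jK_j\le\epsilon/2.\tag{3}$$

For $j\le J$, the inequality $\log(1+t)\le t$ gives $\alpha_jK_j\le576\epsilon/(Bg_j^2)$. These terms sum to at most $1152\epsilon/B$.

For $j>J$, the inequality $\log(1+t)\le\sqrt t$ gives
$$\alpha_jK_j\le288\epsilon\sqrt{n\kappa2^{-j}/B}\le288\epsilon B^{-1/2}\,2^{-(j-J)/2}.$$
These terms sum to at most $720\epsilon/2048$. This proves (3).

### Cells

Let $D=n(m-1)=\dim X$. Let $\mathcal P_k$ be the polyhedral complex obtained by cutting $X$ along all hyperplanes $x_{ia}=t/k$ with $t\in\mathbb Z$. Cells are closed.

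On the relative interior of a cell, each coordinate is either a constant multiple of $1/k$ or lies strictly between two consecutive multiples. Call coordinates of the second kind *free*. A player cannot have exactly one free coordinate, because her probabilities sum to one. A player with $t\ge2$ free coordinates contributes $t-1$ to the dimension. Hence:

$$\text{An $r$-cell has at most $2r$ free coordinates, belonging to at most $r$ players.}\tag{4}$$

Put $j(0)=0$ and $j(r)=\lfloor\log_2r\rfloor$ for $r\ge1$. Let $\mathcal C_D$ be the set of $D$-cells of $\mathcal P_{k_{j(D)}}$. For $r=D-1,\dots,0$, let $\mathcal C_r$ be the set of $r$-cells of $\mathcal P_{k_{j(r)}}$ that lie in the relative boundary of a member of $\mathcal C_{r+1}$. Members of $\mathcal C_r$ are said to have *level* $j(r)$.

The grids are nested and become finer as $r$ decreases. Thus the relative boundary of each member of $\mathcal C_{r+1}$ is a union of members of $\mathcal C_r$. Members of $\mathcal C_{r'}$ with $r'<r$ lie in the $(r-1)$-skeleton of $\mathcal P_{k_{j(r)}}$. It follows that the relative interiors of the members of $\mathcal C=\bigcup_r\mathcal C_r$ partition $X$.

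So $\mathcal C$ is a regular CW decomposition of $X$ into convex polytopes, and $\partial X$ is a subcomplex. By construction, every vertex lies in a member of $\mathcal C_r$ for each $0\le r\le D$. The decomposition does not depend on the game.

**Proposition 4.** In every game, some vertex of $\mathcal C$ is an $\epsilon$-WSNE.

## 3. Two topological lemmas

Homology has coefficients in $\mathbb F_2$. We use two standard facts.

- *Acyclic carrier theorem* [Mu, §13]. Two augmentation-preserving chain maps from a free chain complex that are carried by the same acyclic carrier are chain homotopic.
- *Morse theory* [Mi, §3]. If a Morse function on a manifold without boundary has compact sublevel sets, then each regular sublevel set has the homotopy type of a CW complex with one $q$-cell for each critical point of index $q$ that it contains.

Let $\mathcal T=\{v\in\mathbb R^{n\times m}:\sum_av_{ia}=0\text{ for all }i\}$, a space of dimension $D$. For $\sigma\in\mathcal C$ put
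$$A_\sigma=\{v\in\mathcal T\setminus\{0\}:\ v_{ia}\ge0\text{ whenever }x_{ia}\text{ vanishes identically on }\sigma\}.$$

**Lemma 5.** There is no space $W$, with a continuous map $T:W\to\mathcal T$ and nonempty subsets $L_\sigma\subseteq W$ for $\sigma\in\mathcal C$, such that

1. $L_\sigma\subseteq L_\tau$ whenever $\sigma\subseteq\tau$;
2. $T(L_\sigma)\subseteq A_\sigma$ for every $\sigma$;
3. $\widetilde H_{r-1}(L_\sigma)=0$ whenever $\dim\sigma=r\ge1$.

*Proof.* Suppose these exist. We build a chain map $\varphi$ from the cellular chains of $\mathcal C$ to the singular chains of $W$, with $\varphi(\sigma)$ supported in $L_\sigma$. Send each vertex $\sigma$ to a point of $L_\sigma$. Inductively, if $\dim\sigma\ge1$, then $\varphi(\partial\sigma)$ is a reduced cycle in $L_\sigma$ by condition 1. By condition 3 it bounds a chain in $L_\sigma$, which we take as $\varphi(\sigma)$.

Let $[X]$ be the sum of the $D$-cells. Then $z=\partial[X]$ is the fundamental cycle of the sphere $\partial X$. By condition 2, the cycle $T_\#\varphi(z)=\partial T_\#\varphi([X])$ is a boundary in $\mathcal T\setminus\{0\}$.

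Let $o$ be the uniform profile. The map $\iota(x)=o-x$ is a homotopy equivalence from $\partial X$ to $\mathcal T\setminus\{0\}$. On a cell $\sigma\subseteq\partial X$, some coordinate $x_{ia}$ vanishes identically. For $x\in\sigma$ we have $\iota(x)\in A_\sigma$ and $\iota(x)_{ia}>0$. Hence $A_\sigma$ is star-shaped about $\iota(x)$. The sets $A_\sigma$ increase with $\sigma$, so they form an acyclic carrier on $\partial X$.

This carrier carries both $T_\#\varphi$ and $\iota_\#\mathrm{sd}$, where $\mathrm{sd}$ is barycentric subdivision. So $T_\#\varphi(z)$ is homologous to $\iota_\#\mathrm{sd}(z)$, which is not a boundary in $\mathcal T\setminus\{0\}$. This is a contradiction. ∎

**Lemma 6.** Let $V$ be smooth on a neighbourhood of a simplex $\Delta$, and let $p\ge1$. Suppose that, at every point of $\Delta$, every subspace on which $\nabla^2V$ is positive semidefinite has dimension less than $p$. Then for every $\theta$, the set $L=\{w\in\Delta:V(w)>\theta\}$ satisfies $H_p(L)=0$.

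*Proof.* Take a singular $p$-cycle in $L$. A small homothety towards the barycentre moves it, within $L$, into the relative interior $\Delta^\circ$. On its compact support, $V\ge\theta+4\gamma$ for some $\gamma>0$.

In barycentric coordinates let $\beta(w)=-\sum_c\log w_c$. This function is nonnegative and convex, and tends to infinity at the boundary. Choose $\eta>0$ with $\eta\beta\le\gamma$ on the support of the cycle. By Sard's theorem, there is a linear function $\lambda$ with $|\lambda|\le\gamma$ on $\Delta$ such that
$$G=-V+\eta\beta+\lambda$$
is a Morse function on $\Delta^\circ$. Its sublevel sets are compact. If $\nabla^2G$ is negative definite on a subspace, then $\nabla^2V$ is positive definite there. So all critical points of $G$ have index less than $p$.

Choose a regular value $t\in(-\theta-2\gamma,-\theta-\gamma)$. The set $\{G\le t\}$ contains the cycle and is contained in $L$. It has the homotopy type of a CW complex of dimension less than $p$. Hence the cycle bounds in $L$. ∎

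## 4. Proof of Proposition 4

Suppose that no vertex is an $\epsilon$-WSNE. We construct the objects forbidden by Lemma 5.

### The potential

A *deviation* is a triple $c=(i,a,b)\in[n]\times[m]\times[m]$. There are $M=nm^2$ deviations. For a pure profile $s$ put
$$f_c(s)=u_i(b,s_{-i})-u_i(a,s_{-i})\in[-1,1].$$
Let $W$ be the simplex of probability vectors on deviations. For $w\in W$ define
$$Tw=\sum_{i,a,b}w_{iab}(e_{ib}-e_{ia})\in\mathcal T,\qquad F_w(s)=\sum_cw_cf_c(s)=\sum_{i,a}(Tw)_{ia}\,u_i(a,s_{-i}).$$

Fix a cell $\sigma$ of dimension $r$ and level $j$. Put
$$\bar x_{ia}=\max_{x\in\sigma}x_{ia},\qquad \mu_\sigma(s)=\prod_i\bar x_{is_i},\qquad Z_\sigma=\sum_s\mu_\sigma(s).$$
If player $i$ has $t_i$ free coordinates, then $1\le\sum_a\bar x_{ia}\le1+t_i/k_j$. By (4), $\sum_it_i\le2r\le2^{j+2}$. Concavity of the logarithm gives
$$0\le\log Z_\sigma\le K_j.\tag{5}$$

Define
$$h(t)=\int_0^t\frac{\ell\,dy}{\ell+\log(1+My)}.$$
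This function is smooth on a neighbourhood of $[0,1]$. On $[0,1]$ it satisfies
$$0\le h(t)\le t,\qquad h''(t)=-\frac{\ell}{(t+1/M)\,(\ell+\log(1+Mt))^2}.\tag{6}$$

The potential of $\sigma$ is
$$V_\sigma(w)=\alpha_j\log\sum_s\mu_\sigma(s)e^{F_w(s)/\alpha_j}+\frac\epsilon2\sum_ch(w_c)+\sum_{l<j}\alpha_lK_l.$$
Let $W_\sigma$ be the face of $W$ on which $w_{iab}=0$ whenever $\bar x_{ia}=0$, and set
$$L_\sigma=\{w\in W_\sigma:V_\sigma(w)>\epsilon\}.$$

### Condition 1: monotonicity

Let $\sigma\subseteq\tau$ have levels $j\le j'$. Then $W_\sigma\subseteq W_\tau$, $\mu_\sigma\le\mu_\tau$ and $\alpha_j\ge\alpha_{j'}$. The power mean inequality for the probability measure $\mu_\sigma/Z_\sigma$ gives
$$\alpha_j\log\sum_s\mu_\sigma(s) e^{F_w(s)/\alpha_j}\le(\alpha_j-\alpha_{j'})\log Z_\sigma+\alpha_{j'}\log\sum_s\mu_\sigma(s) e^{F_w(s)/\alpha_{j'}}.$$
The first term on the right vanishes if $j=j'$. Otherwise, by (5), it is at most $\alpha_jK_j\le\sum_{j\le l<j'}\alpha_lK_l$. Therefore $V_\sigma\le V_\tau$, and so $L_\sigma\subseteq L_\tau$.

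### The sets are nonempty

If $\sigma=\{x\}$ is a vertex, then $\mu_\sigma$ is the product distribution $x$. Since $x$ is not an $\epsilon$-WSNE, there is $c=(i,a,b)$ with $x_{ia}>0$ and $\mathbb E_xf_c>\epsilon$. Then $e_c\in W_\sigma$, and Jensen's inequality gives $V_\sigma(e_c)\ge\mathbb E_xf_c>\epsilon$. Every cell contains a vertex, so every $L_\sigma$ is nonempty by monotonicity.

### Condition 2: the image lies in $A_\sigma$

If $w\in W_\sigma$ and $\bar x_{ia}=0$, then $(Tw)_{ia}\ge0$. If $Tw=0$, then $F_w\equiv0$, so (3), (5) and (6) give
$$V_\sigma(w)\le\sum_{l\le j}\alpha_lK_l+\epsilon/2\le\epsilon.$$
Thus $Tw\ne0$ on $L_\sigma$, and $T(L_\sigma)\subseteq A_\sigma$.

### Condition 3: vanishing homology

Let $r\ge1$, so that $2^j\le r$. At a point $w\in W_\sigma$,
$$\nabla^2V_\sigma=\alpha_j^{-1}\Sigma-\Gamma,\qquad \Gamma=\tfrac\epsilon2\,\mathrm{diag}\big(|h''(w_c)|\big).$$
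Here $\Sigma$ is the covariance matrix of $(f_c)_c$ under the probability measure proportional to $\mu_\sigma e^{F_w/\alpha_j}$. In particular, $\Sigma_{cc}\le1$.

Call $c$ *heavy* if $w_c>4/r$, and *light* otherwise. There are fewer than $r/4$ heavy coordinates. For light $c$ we have $Mw_c\le4m^2\,2^{J-j}$, because $n\le2^J$. Hence
$$\ell+\log(1+Mw_c)\le2\ell+\log(1+2^{J-j})\le2\ell+g_j\le3\ell g_j.$$
By (6), $1/|h''(w_c)|\le9\ell g_j^2(w_c+1/M)$.

Let $P$ be the principal submatrix of $\alpha_j^{-1}\Gamma^{-1/2}\Sigma\,\Gamma^{-1/2}$ on the light coordinates. It is positive semidefinite, and
$$\operatorname{tr}P\le\frac{18\ell g_j^2}{\epsilon\alpha_j}\sum_c\left(w_c+\frac1M\right)=\frac{36\ell g_j^2}{\epsilon\alpha_j}=\frac{2^j}4\le\frac r4.$$

Suppose that $\nabla^2V_\sigma$ is positive semidefinite on a subspace $Y$. Let $Y'$ consist of the vectors of $Y$ that vanish on all heavy coordinates. By the min-max principle, $P$ has at least $\dim Y'$ eigenvalues that are at least $1$. So $\dim Y'\le r/4$, and therefore
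$$\dim Y<r/2.$$

If $r=1$, this says that $V_\sigma$ is concave on $W_\sigma$. Then $L_\sigma$ is convex and $\widetilde H_0(L_\sigma)=0$. If $r\ge2$, then $r/2\le r-1$, and Lemma 6 gives $H_{r-1}(L_\sigma)=0$.

All the conditions of Lemma 5 hold, which is a contradiction. ∎

## 5. Proofs of Theorems 1 and 2

Let $x$ be the vertex given by Proposition 4.

**Proof of Theorem 1.** Put $r=\lfloor\delta n\rfloor\le D$ and $j=j(r)$. The vertex $x$ lies in a member of $\mathcal C_r$. By (4), all but at most $r$ players are $k_j$-uniform.

We have $2^{j+1}\ge r+1>\delta n$ and $2^J<2n\kappa$. Hence $g_j\le3+\log_2(\kappa/\delta)$. Since $\kappa\ge4$, it follows that $k_j\le C\kappa\log^4(\kappa/\delta)$ for an absolute constant $C$. Finally, $k_j$ divides every power of two that is at least $k_j$. ∎

**Proof of Theorem 2.** We give two encodings of $x$. Both use the fact that there are $\binom{nm+t}{t}$ nonnegative integer vectors of length $nm$ with sum at most $t$.

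*First encoding.* The vector $k_0x$ is integral. For each $j$, at most $2^{j+1}$ coordinates of $x$ are not multiples of $1/k_j$. If $2^j\le D$, this is (4) with $r=2^j$. Otherwise it holds because $nm\le2D$.

Taking floors coordinatewise, put
$$z^J=\lfloor k_Jx\rfloor,\qquad z^j=\lfloor k_jx\rfloor-\frac{k_j}{k_{j+1}}\lfloor k_{j+1}x\rfloor\quad(0\le j<J).$$
These are nonnegative integer vectors, and $x=\sum_{j=0}^Jz^j/k_j$.

The entries of $z^J$ sum to at most $nk_J\le2B\,2^J$. For $j<J$, the vector $z^j$ has at most $2^{j+2}$ nonzero entries, each less than $16$. Thus every $z^j$ has sum at most $t_j=2B\,2^j$. The logarithm of the number of sequences obeying these bounds is at most
$$\sum_{j=0}^Jt_j\log\big(e(1+nm/t_j)\big)\le2B\sum_{j=0}^J2^j\log\big(2em\,2^{J-j}\big)=O(2^J\log m)=O(\kappa\log N).$$
This gives the first bound in (2).

*Second encoding.* Let $d_i$ be the least power of two for which $x_i$ is $d_i$-uniform. Theorem 1 with $\delta=t/(2n)$ shows that the $t$-th largest $d_i$ is at most $2C\kappa\log^4(2\kappa n/t)$. Summing over $t$ gives $\sum_id_i\le S$ for an explicit integer $S=O(n\kappa\log^4\kappa)$.

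The integer matrix $(d_ix_{ia})$ has sum at most $S$, and normalizing its rows recovers $x$. Since $S/(nm)=O(\kappa^2/m)=O(\epsilon^{-4})$, the number of such matrices is at most
$$\binom{nm+S}{nm}\le\big(e(1+S/(nm))\big)^{nm}=(2/\epsilon)^{O(nm)}.$$

*Algorithm.* Enumerate the smaller family of encodings. Discard those that do not describe a profile, and test each remaining profile against the definition of an $\epsilon$-WSNE. Each test takes polynomial time in exact rational arithmetic. ∎

## 6. Proof of Theorem 3

### 6.1 Upper bounds

For $f:[m]^n\to[-1,1]$, write $f(x)$ for its expectation under the mixed profile $x$.

Say that a random strategy $Y$ is *$R$-coupled* to a strategy $p$ if it can be defined jointly with actions $\omega_1,\dots,\omega_R$ so that

- unconditionally, the $\omega_t$ are independent with law $p$;
- conditionally on $Y$, each $\omega_t$ has law $Y$.

**Lemma 7.** Let $Y_1,\dots,Y_n$ be independent, with $Y_i$ $R$-coupled to $x_i$. Then for $f$ as above and $\gamma>0$,
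$$\Pr[f(Y)-f(x)>\gamma]\le e^{-R\gamma^2/2}.$$

*Proof.* Take the couplings independently, and let $s^t=(\omega_{i,t})_i$. The profiles $s^t$ are independent with law $x$, and $f(Y)=\mathbb E[\frac1R\sum_tf(s^t)\mid Y]$. Jensen's inequality and Hoeffding's lemma give $\mathbb Ee^{\theta(f(Y)-f(x))}\le e^{\theta^2/(2R)}$. Apply Markov's inequality with $\theta=R\gamma$. ∎

The next lemma shows that, away from the boundary of the simplex, a grid of size about $\sqrt R$ is as good as $R$ samples.

**Lemma 8.** Suppose that $p_a\ge\beta>0$ for all $a$, that $R\ge2/\beta$, and that $k\ge4m\sqrt{R/\beta}$. Then some random $k$-uniform strategy is $R$-coupled to $p$.

*Proof.* Use systematic rounding. Let $U$ be uniform on $[0,1)$, put $P_a=p_1+\dots+p_a$ with $P_0=0$, and set
$$Y_a=\big(\lfloor kP_a+U\rfloor-\lfloor kP_{a-1}+U\rfloor\big)/k.$$
Then $Y$ is a $k$-uniform strategy, $\mathbb EY=p$, and $|Y_a-p_a|\le1/k$.

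Let $\hat p(\omega)$ be the empirical distribution of $\omega\in[m]^R$, and let $\mathbb E_0$ denote expectation under $p^{\otimes R}$. Put
$$\psi_a=\operatorname{sgn}(\hat p_a-p_a)-\mathbb E_0\operatorname{sgn}(\hat p_a-p_a),$$
so that $|\psi_a|\le2$ and $\mathbb E_0\psi_a=0$. The multinomial identity
$$\mathbb E_0[\hat p-p\mid\hat p_a]=\frac{\hat p_a-p_a}{1-p_a}\,(e_a-p)$$
gives
$$\mathbb E_0[\psi_a\hat p]=\rho_a(e_a-p),\qquad\text{where }\rho_a=\frac{\mathbb E_0|\hat p_a-p_a|}{1-p_a}.$$

The centred binomial variable $\zeta=R(\hat p_a-p_a)$ has variance $v=Rp_a(1-p_a)\ge1$. Its fourth moment is at most $3v^2+v\le4v^2$. Hölder's inequality gives $\mathbb E_0|\zeta|\ge v^{3/2}/(\mathbb E_0\zeta^4)^{1/2}\ge\sqrt v/2$. Hence $\rho_a\ge\frac12\sqrt{\beta/R}$.

Given $Y$, draw $\omega$ with density
$$1+\sum_a\frac{Y_a-p_a}{\rho_a}\,\psi_a(\omega)$$
with respect to $p^{\otimes R}$. This function has integral $1$, and it is nonnegative by the assumption on $k$. Its average over $Y$ is $1$, so $\omega$ has unconditional law $p^{\otimes R}$. Moreover,
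$$\mathbb E[\hat p\mid Y]=p+\sum_a(Y_a-p_a)(e_a-p)=Y.$$
The density is symmetric in $\omega_1,\dots,\omega_R$, so each $\omega_t$ has conditional law $Y$. ∎

**Proof of (a).** Apply Nash's theorem to the game in which each player's chosen action is independently replaced by a uniform action with probability $\epsilon/2$. The resulting play $x$ is an $\epsilon/2$-NE of the original game, and all its probabilities are at least $\beta=\epsilon/(2m)$.

Let $R=\lceil8m\epsilon^{-2}\log(2/\delta)\rceil$. Then $R\ge2/\beta$ and
$$4m\sqrt{R/\beta}\le17m^2\epsilon^{-3/2}\sqrt{\log(2/\delta)}\le k.$$
Round the players independently using Lemma 8. Apply Lemma 7, with $\gamma=\epsilon/2$, to the functions $u_i(b,s_{-i})-u_i(s)$. The probability that player $i$ can gain more than $\epsilon$ is at most
$$me^{-R\epsilon^2/8}\le m(\delta/2)^m\le\delta.$$
So some outcome has at most $\delta n$ such players. ∎

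For $\delta<1/n$, a weak equilibrium is the same as an $\epsilon$-NE. Applying (a) with $\max\{\delta,1/(2n)\}$ therefore gives the upper bound in (b).

For (c), let $x$ be an exact equilibrium and let $Y_i$ be the empirical distribution of $R$ independent samples from $x_i$. By exchangeability, $Y_i$ is $R$-coupled to $x_i$, and its support lies in that of $x_i$. Apply Lemma 7 to the functions $f_{iab}$ of Section 4 with $x_{ia}>0$. This gives an $R$-uniform $\epsilon$-WSNE as soon as $nm^2e^{-R\epsilon^2/2}<1$.

### 6.2 Lower bounds

**Proposition 9.** For every $k\ge1$ there are binary-action games with the following properties.

- (NE) For fixed $\epsilon<1/2$, the game has $2^{O(k^2)}$ players, and every $\epsilon$-NE uses a probability that is not a fraction with denominator at most $k$.
- (WS) For fixed $\epsilon<1$, the game has $2^{O(k)}$ players, and the same holds for every $\epsilon$-WSNE.

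As in [AB, Proposition 1], we use many observers that test sums of the actions of a few base players. The new ingredient is feedback from the observers to the base players. It excludes all grid profiles, and not only those near a given equilibrium.

*Proof.* Fix $\eta>0$ and choose parameters as follows.

| Case | Condition on $\eta$ | $p$ | $q$ |
|---|---|---|---|
| NE | $\epsilon<(1-5\eta)/2$ | $\frac12+\frac1{4k}$ | $\lceil4k^2/\eta^3\rceil$ |
| WS | $\epsilon<1-5\eta$ | $\frac1{2k}$ | $\lceil4k/\eta^3\rceil$ |

Let $Q=O_\eta(q)$ be the least odd integer with $2^q(q+1)e^{-2\eta^2Q}\le\eta$.

*The game.* Actions are $0$ and $1$, and so are payoffs. There are $q$ base players, with actions $a_1,\dots,a_q$. For each $(v,t)\in\{\pm1\}^q\times\{0,\dots,q\}$ there is a committee of $Q$ observers. An observer in this committee earns $1$ exactly when her action equals the indicator of the event
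$$\sum_{i=1}^qv_i(a_i-p)\ge t.$$

A committee *fires* if a majority of its members play $1$. Let $S$ be the sign vector of a firing committee with the largest $t$, with ties broken by a fixed rule. If none fires, let $S=(1,\dots,1)$. Base player $i$ earns $1$ exactly when $a_i=(1-S_i)/2$. The total number of players is $q+2^q(q+1)Q=2^{O_\eta(q)}$.

*Distance from $p$.* Suppose that an equilibrium of the relevant kind uses only fractions with denominators at most $k$. Let $x_i=\Pr[a_i=1]$, $\xi_i=x_i-p$ and $\Lambda=\sum_{i\le q}|\xi_i|\le q$.

In case NE, each $x_i$ is at most $\frac12$ or at least $\frac12+\frac1{2k}$. So $\Lambda\ge q/(4k)$, while $\sum_ix_i(1-x_i)\le q/4$.

In case WS, each $x_i$ is $0$ or at least $2p$. So $\Lambda\ge q/(2k)$ and $\sum_ix_i\le2\Lambda$.

In both cases every $\xi_i$ is nonzero, and
$$\Lambda\ge1/\eta,\qquad\sum_ix_i(1-x_i)\le\eta^3\Lambda^2.\tag{7}$$

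*The committees.* Call $(v,t)$ *decided* if $|\langle v,\xi\rangle-t|\ge\eta\Lambda$. Its *correct* action is $1$ if $\langle v,\xi\rangle>t$, and $0$ otherwise. By (7) and Chebyshev's inequality, the correct action earns at least $1-\eta$ and the other earns at most $\eta$.

In case WS, members of a decided committee therefore always play correctly. In case NE, each errs independently with probability at most $\epsilon/(1-2\eta)\le\frac12-\eta$. By Hoeffding's inequality and the choice of $Q$, with probability at least $1-\eta$ every decided committee has a correct majority.

On this event the committee $(\operatorname{sgn}\xi,\lfloor(1-\eta)\Lambda\rfloor)$ fires. So the selected committee $(S,t)$ has $t\ge(1-\eta)\Lambda-1\ge(1-2\eta)\Lambda$. Since it fires,
$$\langle S,\xi\rangle>t-\eta\Lambda\ge(1-3\eta)\Lambda.$$
Off this event, $\langle S,\xi\rangle\ge-\Lambda$. Hence $\mathbb E\langle S,\xi\rangle\ge(1-5\eta)\Lambda$, and some base player $i$ satisfies
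$$\operatorname{sgn}(\xi_i)\,\mathbb ES_i\ge1-5\eta.$$

*The contradiction.* The vector $S$ depends only on the observers' actions. So for player $i$, the payoff of action $0$ minus that of action $1$ is $\mathbb ES_i$.

If $x_i>p$, then action $1$ is worse by at least $1-5\eta$. If $x_i<p$, then action $0$ is worse by at least $1-5\eta$. In case WS, the worse action has positive probability. In case NE, it has probability at least $\frac12$. Either way this contradicts the choice of $\eta$. ∎

**Lower bounds in (b) and (c).** For $m>2$, add duplicates of one action. Merging duplicates preserves $k$-uniformity and both equilibrium conditions, so these games have no $k$-uniform equilibrium either.

Suppose the game of Proposition 9 has $n_0\le n$ players. Take $\lfloor n/n_0\rfloor>n/(2n_0)$ disjoint copies, and add players with constant payoffs to reach $n$ players. In any $k$-uniform profile, every copy contains a player who violates the equilibrium condition.

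Thus, if $k$ always suffices for an $(\epsilon,\delta)$-weak equilibrium, then $\min\{n,1/\delta\}<2n_0=2^{O(k^2)}$. If $k$ always suffices for an $\epsilon$-WSNE, then $n<n_0=2^{O(k)}$. This completes the proof of Theorem 3. ∎

The same disjoint copies show that, for fixed $\epsilon<1$ and $n\ge1/\delta$, Theorem 1 requires $k=\Omega(\log(1/\delta))$. So the exceptional players cannot be removed, and the dependence on $\delta$ is optimal up to the power of the logarithm.
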